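# The Bernoulli property of totally positive random fields with application to ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary random fields on $\mathbb Z^d$ that are multivariate totally positive of order 2 ($\mathrm{MTP}_2$), that is, whose finite marginals satisfy the FKG lattice condition. We prove that such a field is isomorphic to a Bernoulli shift if and only if its covariances tend to zero. For finite state spaces this is also equivalent to tail triviality. No rate of decay, Markov property or Gibbs specification is assumed. Hence the ergodic hierarchy between mixing and the Bernoulli property collapses under total positivity, in contrast to positive association, which allows mixing with zero entropy. Finally, we deduce that every extremal translation invariant Gibbs measure of an attractive interaction is Bernoulli, including those between the minimal and the maximal measure.

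## 1. Introduction and motivation

This paper concerns the problem of deciding from the covariances of a positively dependent random field whether it is a factor of an i.i.d. field. On $\mathbb Z^d$ such factors are exactly the *Bernoulli* fields, those isomorphic to an i.i.d. field [21]. Bernoulli fields have the Kolmogorov (K) property, and K fields are mixing. Neither implication can be reversed, and there are even Markov random fields that are K but not Bernoulli [12].

Under positive dependence, two kinds of results are available. For associated fields, decay of covariances implies mixing [15, 19], but it does not imply positive entropy; see Example 7.2. For attractive specifications, the minimal and maximal Gibbs measures are Bernoulli. This goes back to Ornstein and Weiss for the Ising model, see [1], and extends to the random-cluster model and other monotone models [10, 11]. These arguments use monotone convergence from an extreme boundary condition, which is available neither for intermediate phases nor for fields given only by their marginals. See [3] for recent work on unique equilibrium measures and further references.

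We settle the problem for all $\mathrm{MTP}_2$ fields. To our knowledge, it was not known even whether a nonconstant mixing $\mathrm{MTP}_2$ sequence has positive entropy. We obtain the following results:

- A stationary binary $\mathrm{MTP}_2$ field on $\mathbb Z^d$ is Bernoulli if and only if it is tail trivial, if and only if its covariances tend to zero (Theorem 6.1). The Bernoulli criterion extends to real-valued fields (Corollary 6.3).
- A transitive binary $\mathrm{MTP}_2$ vector whose covariances are all small is close to an independent vector, uniformly in the number of variables (Corollary 5.5).
- All extremal translation invariant Gibbs measures of attractive interactions are Bernoulli. In particular, K implies Bernoulli for attractive interactions of finite range (Theorem 7.1).

The main step is to show that a very noisy observation of the entire field says almost nothing about a single variable. This is delicate because the covariances need not be summable. We use Gaussian observations, that is, stochastic localization [6, 7], which was applied to factors of i.i.d. in [18].

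Sections 2 and 3 collect notation and basic estimates. Section 4 shows that information cannot appear while the observation time grows by a bounded factor. Section 5 shows that it cannot accumulate slowly either. We combine these facts in Section 6 and give applications and counterexamples in Section 7.

## 2. Preliminaries

Let $I$ be a set of size $n$ and let $X\in\{-1,1\}^I$ have mass function $p$ and mean $\theta$. We call $X$ $\mathrm{MTP}_2$ if
$$p(x)p(y)\le p(x\wedge y)\,p(x\vee y)\qquad\text{for all }x,y.$$
Zeros of $p$ are allowed. A random field is $\mathrm{MTP}_2$ if all its finite marginals are. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_1$ for the $\ell_1$ norm and $\|\cdot\|$ for the Frobenius norm.

We use the following standard facts [14]. The $\mathrm{MTP}_2$ property is preserved by marginalization, by conditioning on coordinates, and by tilting to $p_y(x)\propto p(x)e^{\langle y,x\rangle}$. An $\mathrm{MTP}_2$ vector is *associated*: its increasing functions have nonnegative covariances. Conditional expectations of increasing functions increase with the conditioning values and with the tilt.

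If $(U,U')$ is associated and $\varphi,\varphi'$ are increasing and 1-Lipschitz, then
$$0\le \operatorname{cov}(\varphi(U),\varphi'(U'))\le \operatorname{cov}(U,U'),\tag{2.1}$$
because $u-\varphi(u)$ is also increasing; cf. [19]. Since $X_j$ is binary,
$$\mathbb E\,\big|\mathbb E[X_i\mid X_j]-\theta_i\big|=\operatorname{cov}(X_i,X_j).\tag{2.2}$$

Let $O$ consist of some coordinates of $X$, each observed exactly or with independent additive Gaussian noise. Then $O$ is associated, $\mathbb E[X\mid O]$ increases in $O$, and $X$ is $\mathrm{MTP}_2$ given $O$. Both terms in the law of total covariance are therefore nonnegative, so
$$\mathbb E\operatorname{cov}(X_i,X_j\mid O)\ \text{ and }\ \operatorname{cov}\big(\mathbb E[X_i\mid O],\mathbb E[X_j\mid O]\big)\ \text{ lie in }[0,\operatorname{cov}(X_i,X_j)].\tag{2.3}$$

**Definition 2.1.** Let $N_\delta(i)=\{i\}\cup\{j:\operatorname{cov}(X_i,X_j)>\delta\}$. We call $X$ *$(\delta,L)$-sparse* if $|N_\delta(i)|\le L$ for all $i$.

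We also need three results of Ornstein theory on $\mathbb Z^d$ [21]. Factors of i.i.d. fields are Bernoulli. A system generated by an increasing sequence of Bernoulli factors is Bernoulli. Bernoulli fields with a given finite state space are closed in the metric $\bar d$, the limit over large boxes of the smallest expected fraction of disagreements in a coupling. Constant fields count as Bernoulli.

## 3. Totally positive vectors in Gaussian noise

In Sections 3–5, $X\in\{-1,1\}^I$ is $\mathrm{MTP}_2$. We first describe the observation process and then compare it with observations of a random subset.

### 3.1. The observation process

Let $\psi(y)=\log\mathbb E e^{\langle y,X\rangle}$, $m=\nabla\psi$ and $A=\nabla^2\psi$. Then $m(y)$ and $A(y)$ are the mean and covariance matrix of $p_y$. Hence $0\le A_{ij}\le1$, $m$ is increasing, and $\psi$ is supermodular.

Let $Y(t)=tX+B(t)$, where $B$ is an independent standard Brownian motion. The law of $X$ given the path up to time $t$ is $p_{Y(t)}$. Write $M(t)=m(Y(t))$ and $A(t)=A(Y(t))$. By the innovation theorem, there is a Brownian motion $W$ with
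$$dY=M\,dt+dW,\qquad dM=A\,dW;$$
see [7]. We measure the information about $X_i$ by
$$v_i(t):=\operatorname{var}M_i(t)=\mathbb E\int_0^t\sum_jA_{ij}(u)^2\,du.\tag{3.1}$$
This function is continuous and increasing, and $v_i(t)\le\min(1,nt)$. Since $\operatorname{tr}A=n-|m|^2$, Itô's formula shows that any process $dZ=u\,dt+dW$ with bounded adapted drift satisfies
$$d\psi(Z)=\tfrac12\big(n+|u|^2-|u-m(Z)|^2\big)dt+\langle m(Z),dW\rangle.\tag{3.2}$$

The first part of the next lemma is a form of the mismatched estimation identity [25]. The filtration may be any one for which $W$ is a Brownian motion and $Y$ is adapted.

**Lemma 3.1.** *Let $k_t(h)=\mathbb E[\psi(Y(t)+h)-\psi(Y(t))-\langle h,M(t)\rangle]$. If $h$ is integrable and measurable at time $s$, and $c\in\mathbb R$, then*

1. $\int_s^\infty\mathbb E|m(Y(t)+h)-M(t)|^2dt\le2k_s(h)$,
2. $k_t(c\mathbf 1)\le nc^2/(2t)$,
3. $\mathbb E|m(Y(t)+c\mathbf 1)-M(t)|_1\le2n|c|/t$.

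*Proof.* By convexity, $k_t(h)\ge0$. By (3.2), its derivative for $t>s$ is $-\frac12\mathbb E|m(Y+h)-M|^2$. This gives (1).

The density of $Y(t)$ is $f(y)\propto\exp(\psi(y)-|y|^2/2t)$. Jensen's inequality gives $\mathbb E\log\big(f(Y(t)+c\mathbf 1)/f(Y(t))\big)\le0$, which is (2).

Since $m$ is increasing, the left side of (3) equals $|\partial_ck_t(c\mathbf 1)|$. By convexity in $c$, this is at most $k_t(2c\mathbf 1)/|c|$. ∎

### 3.2. Observation of a random subset

The following comparison uses the usual tensorization argument for less noisy channels; cf. [23].

**Lemma 3.2.** *Let $S\subseteq I$ contain each index independently with probability $\lambda$. For $t,\tau\le1$,*

1. *if $\lambda\ge14t$, then $v_i(t)\le\operatorname{var}\mathbb E[X_i\mid S,X_S]$;*
2. *if $t\ge28\lambda\tau$, then $\operatorname{var}\mathbb E[X_i\mid S,Y_S(\tau)]\le v_i(t)$.*

*Proof.* Consider first one binary variable with mean $a$. Let $\phi_\pm$ be the $N(\pm t,t)$ densities and $\phi_a$ their mixture with weights $(1\pm a)/2$. After Gaussian observation, the posterior mean has variance $(1-a^2)^2J_t(a)$, where
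$$J_t(a)=\int\frac{(\phi_+-\phi_-)^2}{4\phi_a}.$$
The Cramér–Rao inequality gives $J_t(a)\ge t^2/(t+t^2)\ge t/2$. Convexity in $a$ gives $J_t(a)\le(e^{4t}-1)/4\le14t$. Exact observation with probability $\lambda$ gives variance $\lambda(1-a^2)$. Both comparisons therefore hold for one variable and every prior.

Now replace the observations one coordinate $j$ at a time. Given all other observations, the conditional mean of $X_i$ is an affine function of the posterior mean of $X_j$. So the one-variable comparison applies at each step. ∎

## 4. Approximation by functions of few independent variables

In this section we show that $X$ has a simple structure whenever a weak observation carries little information. We then apply this to a random subset of the variables.

### 4.1. The approximation

**Proposition 4.1.** *For $v,t\in(0,1]$ there is $\delta=\delta(v,t)>0$ with the following property. If $\sum_iv_i(t)\le vn$, then $X$ can be realized as a function of independent variables $(\xi_j)_{j\in I}$ so that*
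$$\sum_i\mathbb P(X_i\ne Z_i)\le14v^{1/4}n,$$
*where each $Z_i\in\{-1,1\}$ is a function of $(\xi_j:j\in N_\delta(i))$.*

We need a continuous version of Friedgut's junta theorem; see [2, 4]. We include the standard hypercontractive proof.

**Lemma 4.2.** *Let $f$ be an increasing function of a standard Gaussian vector $G$, with $f(z+c\mathbf 1)-f(z)\le Cc$ for all $z$ and $c\ge0$. For every $\varepsilon>0$ there is a set $J$, of size bounded in terms of $C$ and $\varepsilon$, such that $\|f-\mathbb E[f\mid G_J]\|_{L^2}\le\varepsilon$.*

*Proof.* The function is Lipschitz, with $\partial_jf\ge0$ and $\sum_j\partial_jf\le C$ almost everywhere. For the Ornstein–Uhlenbeck semigroup,
$$\|f-P_\sigma f\|_{L^2}^2\le\sigma\,\mathbb E|\nabla f|^2\le\sigma C^2.$$
Let $J=\{j:\mathbb E\partial_jf>\kappa\}$, so $|J|\le C/\kappa$. With $r=1+e^{-2\sigma}<2$, the Poincaré inequality and hypercontractivity give
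$$\|P_\sigma f-\mathbb E[P_\sigma f\mid G_J]\|_{L^2}^2\le\sum_{j\notin J}\|\partial_jf\|_{L^r}^2\le C^{3-2/r}\kappa^{2/r-1}.$$
Choose first $\sigma$ and then $\kappa$ small. ∎

*Proof of Proposition 4.1.* Order $I$ and write $Y=Y(t)$. Let $\xi_j=(G_j,G_j')$ be independent pairs of independent standard Gaussian variables.

*Construction.* Generate $Y_1,Y_2,\dots$ successively from $G_1,G_2,\dots$ by conditional quantile transforms. The law of $Y_j$ given $Y_{<j}$ is a mixture of $N(\pm t,t)$ whose weight on the upper component increases in $Y_{<j}$. So $Y$ increases in $G$. Similarly, let $g(y,G')$ be the sample from $p_y$ generated by successive conditional quantile transforms of $G'$. It increases in both arguments. Set $X=g(Y,G')$.

Let $\tilde Y=t\theta+\sqrt t\,G$. By Girsanov's theorem,
$$\mathrm{KL}(Y\,\|\,\tilde Y)\le\tfrac12\int_0^t\mathbb E|M(u)-\theta|^2du\le tvn/2.$$
Apply Talagrand's one-dimensional transport inequality [24] to each conditional law and sum using the chain rule. This gives $\mathbb E|Y-\tilde Y|^2\le2t\,\mathrm{KL}(Y\|\tilde Y)$, so
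$$\mathbb E|Y-\tilde Y|_1\le t\sqrt v\,n.\tag{4.1}$$

*Influences.* Resample $G_j$, obtaining $Y^*$ and $X^*$. Given $Y_{\le j}$ and $Y_j^*$, the two outcomes are ordered. Hence $\mathbb E|X_i-X_i^*|$ is the expected absolute difference of their conditional means, and
$$\mathbb E|X_i-X_i^*|\le2\,\mathbb E\big|\mathbb E[X_i\mid Y_{\le j}]-\mathbb E[X_i\mid Y_{<j}]\big|.$$
Replacing $Y_j$ by $X_j$ in the conditioning can only increase the right side. By (2.2) and (2.3), it is at most $2\operatorname{cov}(X_i,X_j)$. The same bound holds for $G_j'$, by conditioning on $(Y,X_{<j})$. Therefore
$$\big\|X_i-\mathbb E[X_i\mid\xi_{I\setminus\{j\}}]\big\|_{L^1}\le4\operatorname{cov}(X_i,X_j).\tag{4.2}$$

*Smoothing.* Let $b=\sqrt{tv}$ and
$$f(\xi)=\frac1{2b}\int_{-b}^bg(\tilde Y+a\sqrt t\,\mathbf 1,\;G'+a\mathbf 1)\,da.$$
Each $f_i$ satisfies the hypothesis of Lemma 4.2 with $C=1/b$. Both $X$ and $f$ are bounded above by
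$$X^+=g(Y^+,G'+b\mathbf 1),\qquad Y^+=Y\vee(\tilde Y+t\sqrt v\,\mathbf 1).$$
By (4.1), $\mathbb E|Y^+-Y|_1\le2t\sqrt v\,n$. Given $G$, the law of $X^+$ has relative entropy at most $nb^2/2$ with respect to $p_{Y^+}$, by data processing. For $c>0$, the entropy inequality and Lemma 3.1(2) now give
$$\begin{aligned}c\,\mathbb E\langle\mathbf 1,X^+\rangle&\le\tfrac12nb^2+\mathbb E[\psi(Y^++c\mathbf 1)-\psi(Y^+)]\\&\le\tfrac92t\sqrt v\,n+c\langle\mathbf 1,\theta\rangle+\frac{nc^2}{2t}.\end{aligned}$$
Here we used that $\psi$ is 1-Lipschitz in $\ell_1$. Taking $c=3tv^{1/4}$ yields $\mathbb E|X^+-X|_1\le3v^{1/4}n$. Together with the symmetric lower bound, this shows $\mathbb E|X-f|_1\le6v^{1/4}n$.

*Conclusion.* Lemma 4.2 with $\varepsilon=v^{1/4}$ provides sets $J_i\subseteq I$ of size at most $k=k(v,t)$ with
$$\sum_i\|X_i-\mathbb E[X_i\mid\xi_{J_i}]\|_{L^1}\le2\,\mathbb E|X-f|_1+v^{1/4}n\le13v^{1/4}n.$$
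By (4.2), replacing $J_i$ with $J_i\cap N_\delta(i)$ costs at most $4k\delta$ for each $i$. Choose $\delta$ with $4k\delta\le v^{1/4}$, and let $Z_i$ be the sign of the resulting conditional expectation. ∎

### 4.2. Time intervals of bounded ratio

The point of the next result is that the final bound does not depend on $K$.

**Proposition 4.3.** *For $v\in(0,1]$ and $K\ge1$ there are $\delta,c>0$ with the following property. If $X$ is $(\delta,L)$-sparse, $0<t\le c/L$, and $v_i(t)\le v$ for all $i$, then*
$$\sum_iv_i(Kt)\le71v^{1/16}n.$$

*Proof.* Put $\lambda=14Kt$ and $\tau=\min(v,1/(784K))$. Let $\delta=\delta(\sqrt v,\tau)$ be as in Proposition 4.1, and choose $c$ so that $4L\lambda\le v$. Independently assign each index to $S'$, to $S''$, or to neither, with probabilities $\lambda,\lambda,1-2\lambda$. Let $S=S'\cup S''$, and let $v_i^S$ denote (3.1) for the marginal $X_S$.

By Lemma 3.2(2), $\mathbb E[v_i^S(\tau)\mid i\in S]\le v+\tau\le2v$, since the observation of $i$ itself adds at most $\tau$. Call $S$ *bad* if $\sum_{i\in S}v_i^S(\tau)>\sqrt v\,|S|$. Then $\mathbb E[|S|;\,S\text{ bad}]\le4\sqrt v\,\lambda n$.

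If $S$ is not bad, apply Proposition 4.1 to $X_S$. The errors $e_i=\mathbb P(X_i\ne Z_i)$ sum to at most $14v^{1/8}|S|$. The $Z_i$ with $N_\delta(i)\cap S=\{i\}$ are independent; let $b(S)$ count the remaining indices. By Fano's inequality, $H(X_i\mid Z_i)$ and $H(Z_i\mid X_i)$ are at most $2\sqrt{e_i}$. Hence
$$T(S):=\sum_{i\in S}H(X_i)-H(X_S)\le4\sum_{i\in S}\sqrt{e_i}+b(S)\le15v^{1/16}|S|+b(S).$$
We have $\mathbb Eb(S)\le4L\lambda^2n$, and always $T(S)\le|S|$. It follows that $\mathbb ET(S)\le35v^{1/16}\lambda n$.

On the other hand, subadditivity of entropy and Pinsker's inequality give
$$T(S)\ge\sum_{i\in S''}\big(H(X_i)-H(X_i\mid X_{S'})\big)\ge\tfrac12\sum_{i\in S''}\operatorname{var}\mathbb E[X_i\mid X_{S'}].$$
Given $S'$, each $i\notin S'$ belongs to $S''$ with probability at least $\lambda$. Therefore
$$\sum_i\operatorname{var}\mathbb E[X_i\mid S',X_{S'}]\le70v^{1/16}n+\lambda n,$$
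and Lemma 3.2(1) finishes the proof. ∎

## 5. Uncrossing and the growth of information

Proposition 4.3 leaves open that $v_i(t)$ grows slowly over many scales of $t$. We now exclude this. Once a little information about $X_i$ is present, almost no more arrives after a bounded factor in time, until $t$ is of order $1/L$.

**Theorem 5.1.** *For $v,\varepsilon\in(0,1)$ there are $\delta,c>0$ and $K\ge1$ with the following property. Let $X$ be $(\delta,L)$-sparse, let $t_1>0$, and put $I_0=\{i:v_i(t_1)\ge v\}$. If $Kt_1\le T\le c/L$, then*
$$\sum_{i\in I_0}\big(v_i(T)-v_i(Kt_1)\big)\le\varepsilon n.$$

The proof compares two copies of the observation process and rests on three lemmas.

### 5.1. Two copies with common noise

Fix $s>0$. Let $Y(s)$ and $Y'(s)$ be independent copies of the observation at time $s$. From time $s$ on, let both solve $dY=m(Y)dt+dW$ with the *same* Brownian motion $W$, independent of the starting points. Each has the law of the observation process. Write $M'=m(Y')$ and
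$$D(t)=\int_s^t(M'-M)\,du.$$

The first lemma says that the coordinatewise maximum of the two accumulated drifts nearly solves the same equation. It rests on the supermodularity of an entropic control problem. Discrete forms of this structure appear in [9] and [16].

**Lemma 5.2.** *Let $u_j^\vee=M_j'$ if $D_j>0$ and $u_j^\vee=M_j$ otherwise. Then $e=m(Y+D\vee0)-u^\vee$ satisfies $\int_s^\infty\mathbb E|e|^2dt\le2sn$.*

*Proof.* For a bounded adapted drift $u$, let $Y^u(t)=Y(s)+\int_s^tu+W(t)-W(s)$. By (3.2), for every horizon $T$,
$$\mathcal R(u):=\tfrac12\mathbb E\int_s^T|u-m(Y^u)|^2=\text{const}+\tfrac12\mathbb E\int_s^T|u|^2-\mathbb E\psi(Y^u(T)).$$
Clearly $\mathcal R(M)=0$. Moreover $Y^{M'}=Y'+h$ with $h=Y(s)-Y'(s)$, so Lemma 3.1(1) for $Y'$ gives
$$\mathcal R(M')\le\mathbb E\langle Y'(s)-Y(s),M'(s)\rangle=s(n-|\theta|^2)\le sn.$$

Let $u^\wedge=M+M'-u^\vee$. The processes driven by $u^\vee$ and $u^\wedge$ are the maximum and minimum of $Y$ and $Y+D$. Also $|u^\vee|^2+|u^\wedge|^2=|M|^2+|M'|^2$. Supermodularity of $\psi$ therefore gives
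$$\mathcal R(u^\vee)+\mathcal R(u^\wedge)\le\mathcal R(M)+\mathcal R(M')\le sn.$$
Let $T\to\infty$. ∎

Consequently, variables on which the copies are ordered in opposite ways can hardly interact. Define
$$\Gamma^\pm(t)=\sum_{i,j}A_{ij}(t)^2\;\mathbf 1\{\pm D_i(t)\ge wt/2\}\;\mathbf 1\{\pm(M_j'(t)-M_j(t))\le0\}.$$

**Lemma 5.3.** *If $0<w\le1$ and $R\ge(8/w)^3$, then, with an absolute constant $C$,*
$$\int_{Rs}^\infty\mathbb E[\Gamma^++\Gamma^-]\,dt\le Cw^{-1}R^{-1/6}n.$$

*Proof.* By symmetry it suffices to treat $\Gamma^+$. Fix an interval $E=[r,(1+w/16)r]$ with $r\ge Rs$, and put
$$\rho=(s/r)^{1/3}\le w/8,\qquad c=\rho r,\qquad b_0=\rho^{3/2}r.$$
Let $P=\{i:D_i(r)\ge wr/4\}$ and $Q(t)=\{j:M_j'(t)\le M_j(t)\}$. Each $D_i$ changes by at most $wr/8$ on $E$. So, for $t\in E$, the set $P$ contains every $i$ with $D_i(t)\ge wt/2$, and $c\mathbf 1_P\le D(t)\vee0$.

Let $a$ and $b$ be uniform on $[0,c]$ and $[0,b_0]$, independent of each other and of everything else. Set $h=a\mathbf 1_P-b\mathbf 1$ and $A^h=A(Y+h)$. Since $0\le A^h_{ij}\le1$,
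$$\Gamma^+\le2\sum_{i\in P,\,j\in Q}A_{ij}^h+2\|A^h-A\|^2.\tag{5.1}$$

*The first term.* For $j\in Q$ we have $u_j^\vee\le M_j$. Monotonicity of $m$ gives
$$\begin{aligned}\int_0^c\sum_{i\in P}A_{ij}^h\,da&=m_j(Y+c\mathbf 1_P-b\mathbf 1)-m_j(Y-b\mathbf 1)\\&\le|e_j|+M_j-m_j(Y-b_0\mathbf 1).\end{aligned}$$
By Lemma 5.2, Cauchy–Schwarz and Lemma 3.1(3),
$$\mathbb E\int_E\sum_{i\in P,\,j\in Q}A_{ij}^h\,dt\le\frac{n\sqrt{2sr}+2nb_0}{c}\le4n\sqrt\rho.\tag{5.2}$$

*The second term.* Let $z=m(Y+h)-M$ and $\Delta=m(Y+c\mathbf 1)-m(Y-c\mathbf 1)$, so that $|z_i|\le\Delta_i\le2$. The vector $h$ is fixed during $E$. Differentiating $\operatorname{tr}A=n-|m|^2$ shows that the Laplacian of $m$ is $-2Am$. Itô's formula then gives $dz=-A^hz\,dt+(A^h-A)\,dW$. Hence, with $r'$ the right endpoint of $E$,
$$\mathbb E\int_E\|A^h-A\|^2dt\le\mathbb E|z(r')|^2+2\,\mathbb E\int_Ez^TA^hz\,dt.$$
By Lemma 3.1(3), $\mathbb E|z(r')|^2\le2\,\mathbb E|\Delta(r')|_1\le8n\rho$.

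Since $A^h$ is symmetric with nonnegative entries, $z^TA^hz\le\sum_i\Delta_i^2(A^h\mathbf 1)_i$. Also $\int_0^{b_0}(A^h\mathbf 1)_i\,db\le2$, as this integral is an increment of $m_i$. Finally, Lemma 3.1(1) and (2) give $\int_r^\infty\mathbb E|\Delta|^2dt\le4nc^2/r$. Thus
$$\mathbb E\int_E\|A^h-A\|^2dt\le8n\rho+\frac{16nc^2}{b_0r}\le24n\sqrt\rho.\tag{5.3}$$

By (5.1)–(5.3), $\int_E\mathbb E\Gamma^+dt\le56n(s/r)^{1/6}$. Sum over $r=Rs(1+w/16)^k$, $k\ge0$. ∎

Let $\mathcal G$ be generated by $Y(s)$ and $W$. It determines the first copy and is independent of $Y'(s)$. Define the conditional ranks
$$r_i^-(t)=\mathbb P(M_i'(t)\le M_i(t)\mid\mathcal G),\qquad r_i^+(t)=\mathbb P(M_i'(t)\ge M_i(t)\mid\mathcal G).$$
The third lemma shows that $M_i$ moves little while its rank is extreme.

**Lemma 5.4.** *If $q=1/(2k)$ for an integer $k\ge1$, then*
$$\mathbb E\int_s^\infty\mathbf 1\{\min(r_i^-,r_i^+)<q\}\,d\langle M_i\rangle\le32q.$$

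*Proof.* Take $k$ copies with independent starting points and common $W$, and let $\underline M$ be the minimum of their $i$th posterior means. Then $1-\underline M$ is a continuous submartingale with values in $[0,2]$, so its expected quadratic variation is at most 4.

While one copy is the unique minimizer, its quadratic variation agrees with that of $\underline M$. By exchangeability, the first copy accumulates at most $4/k$ in expectation at such times. On $\{r_i^-<q\}$ it is the unique minimizer with conditional probability at least $(1-q)^{k-1}\ge1/2$. So these times contribute at most $8/k=16q$. The same holds for $r_i^+$. ∎

### 5.2. Proof of Theorem 5.1

Put $w=v/32$. We shall choose $q=1/(2k)\le w$, then $R\ge(8/w)^3$, an integer $J$, and $c$. Set
$$\eta=qw/4,\qquad\delta=(qw^2/4)^2,\qquad K=R^J.$$
Since $\sum_iv_i\le n$, some $s\in\{t_1,Rt_1,\dots,R^{J-1}t_1\}$ satisfies
$$\sum_i\big(v_i(Rs)-v_i(s)\big)\le n/J.\tag{5.4}$$
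We start the two copies at this time $s$. For $i\in I_0$, the positive and negative parts of $M_i(s)-\theta_i$ have mean at least $v/4=8w$ and are bounded by 2. Hence
$$\mathbb P(M_i(s)\ge\theta_i+4w)\ge2w,\qquad\mathbb P(M_i(s)\le\theta_i-4w)\ge2w.\tag{5.5}$$

*Stopping.* Say that a copy has *leaked* at $i$ by time $t$ if its $i$th posterior mean was at least $\theta_i+3w$ at time $s$ and has since reached $\theta_i+w$, or was at most $\theta_i-3w$ and has since reached $\theta_i-w$. Let
$$\alpha_i(t)=\mathbb P(\text{leak at }i\text{ by time }t\mid W),\qquad\beta_i(t)=\mathbb E[(M_i(t)-M_i(s))^2\mid W].$$
These processes are the same for both copies, right-continuous, and adapted to $W$. Let $\tau_i$ be the minimum of $T$ and $\inf\{t:\alpha_i(t)>\eta\text{ or }\beta_i(t)>w^3\}$. Define the $\mathcal G$-measurable set
$$U(t)=\{i\in I_0:\ t<\tau_i,\ \min(r_i^-(t),r_i^+(t))\ge q\}.$$

*Interactions within $U$.* Fix $t\in[Rs,T]$ and condition on $\mathcal G$. Let $U^-$ consist of those $i\in U$ with $\int_s^t(M_i-\theta_i)\,du\le0$. Fix $j\in U$, and put $a_i=A_{ij}^2\mathbf 1\{i\in U^-\}$ and $\Sigma=\sum_ia_i$.

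Let $\varphi_i$ be $(M_i'(s)-\theta_i-3w)/w$ truncated to $[0,1]$. These variables are independent of $\mathcal G$, and $\mathbb E\varphi_i\ge2w$ by (5.5). By (2.1), (2.3), sparsity and $a_i\le1$,
$$\operatorname{var}\Big(\sum_ia_i\varphi_i\;\Big|\;\mathcal G\Big)\le\frac{\delta}{w^2}\Sigma^2+L\Sigma.$$
If $i\in U^-$, $\varphi_i>0$, and the second copy has not leaked at $i$, then $D_i(t)\ge w(t-s)\ge wt/2$. A leak has conditional probability at most $\eta$. The event $F=\{M_j'(t)\le M_j(t)\}$ has conditional probability at least $q$. Therefore
$$\begin{aligned}\mathbb E\Big[\mathbf 1_F\sum_ia_i\mathbf 1\{D_i\ge wt/2\}\;\Big|\;\mathcal G\Big]&\ge\mathbb E\Big[\mathbf 1_F\sum_ia_i\varphi_i\;\Big|\;\mathcal G\Big]-\eta\Sigma\\&\ge2qw\Sigma-\frac{\sqrt\delta}{w}\Sigma-\sqrt{L\Sigma}-\eta\Sigma\\&\ge qw\Sigma-\frac L{2qw}.\end{aligned}$$
The symmetric estimate holds for $U\setminus U^-$. Summing over $j\in U$ gives
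$$\mathbb E\|A_{UU}\|^2\le\frac{\mathbb E[\Gamma^++\Gamma^-]}{qw}+\frac{Ln}{(qw)^2}.\tag{5.6}$$

*Motion within $U$.* Let $\mu_k\ge0$ and $x_k$ be the eigenvalues and orthonormal eigenvectors of $A$, and let $\Pi$ project onto the coordinates in $U$. Then
$$\sum_{i\in U}\sum_jA_{ij}^2=\sum_k\mu_k^2|\Pi x_k|^2\le\Big(\sum_k\mu_k^2|\Pi x_k|^4\Big)^{1/2}\|A\|\le\|A_{UU}\|\,\|A\|.$$
Recall that $\int_0^\infty\mathbb E\|A\|^2dt\le n$. Cauchy–Schwarz, (5.4), (5.6) and Lemma 5.3 yield
$$\mathbb E\int_s^T\sum_{i\in U(t)}d\langle M_i\rangle\le\zeta n,\qquad\zeta:=\frac1J+\Big(\frac{C}{qw^2R^{1/6}}+\frac c{(qw)^2}\Big)^{1/2}.\tag{5.7}$$

*Stopping is rare.* By (5.7) and Lemma 5.4,
$$\sum_{i\in I_0}\mathbb E\beta_i(\tau_i)=\sum_{i\in I_0}\mathbb E\int_s^{\tau_i}d\langle M_i\rangle\le(\zeta+32q)n.\tag{5.8}$$

For leaks we need a bound without the term $32q$. If $t<\tau_i$, then (5.5) and Chebyshev's inequality show that each of the events $\{M_i'(t)\le\theta_i-2w\}$ and $\{M_i'(t)\ge\theta_i+2w\}$ has conditional probability at least $2w-w/4\ge q$. So $i\in U(t)$ whenever $i\in I_0$, $t<\tau_i$ and $|M_i(t)-\theta_i|\le2w$.

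A leak forces $M_i$ to traverse an interval of length $w$ inside this band. The martingale $\int_s^t\mathbf 1\{|M_i-\theta_i|\le2w\}\,dM_i$ then reaches absolute value $w/2$. By Doob's inequality and (5.7),
$$\sum_{i\in I_0}\mathbb E\alpha_i(\tau_i)\le4\zeta n/w^2.\tag{5.9}$$

If $\tau_i<T$, then $\alpha_i(\tau_i)\ge\eta$ or $\beta_i(\tau_i)\ge w^3$. The conditional expected quadratic variation of $M_i$ after $\tau_i$ is at most 1. Hence (5.8), (5.9) and Markov's inequality give
$$\frac1n\sum_{i\in I_0}\big(v_i(T)-v_i(s)\big)\le(1+w^{-3})(\zeta+32q)+\frac{4\zeta}{w^2\eta}.$$
Choose $q$ so that $32q(1+w^{-3})\le\varepsilon/2$. Then choose $R,J$ large and $c$ small, so that the terms involving $\zeta$ total at most $\varepsilon/2$. All choices depend only on $v$ and $\varepsilon$. Since $s\le Kt_1$, the theorem follows. ∎

### 5.3. Transitive distributions

Call $X$ *transitive* if its law is invariant under a transitive group of permutations of $I$.

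**Corollary 5.5.** *For every $\varepsilon\in(0,1)$ there is $\delta>0$, independent of $n$, with the following property. If $X$ is transitive and $\operatorname{cov}(X_i,X_j)\le\delta$ for all $i\ne j$, then $X$ can be coupled with independent $Z_i$ so that $\sum_i\mathbb P(X_i\ne Z_i)\le\varepsilon n$.*

*Proof.* Here $L=1$ and all $v_i$ coincide. Put $v_0=(\varepsilon/14)^4$ and choose $v$ with $71v^{1/16}\le v_0/2$. Take the constants of Theorem 5.1 for $(v,v_0/2)$, and those of Proposition 4.3 for $(v,K)$. Let $T\le1$ be below both constants $c$.

If $v_i(T)>v$, apply both results at the time $t_1$ with $v_i(t_1)=v$. They give $v_i(Kt_1)\le v_0/2$ and then $v_i(T)\le v_0$. So $v_i(T)\le v_0$ in either case, and Proposition 4.1 applies for small $\delta$. ∎

## 6. Totally positive random fields

We now consider binary fields indexed by $\mathbb Z^d\times\{1,\dots,\ell\}$ and stationary under $\mathbb Z^d$. The finite factor accommodates edge variables and larger state spaces. The *tail* is the intersection, over finite sets $\Lambda$, of the $\sigma$-fields generated by the variables outside $\Lambda$.

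**Theorem 6.1.** *For a stationary binary $\mathrm{MTP}_2$ field $X$, the following are equivalent:*

- *(a) $\operatorname{cov}(X_i,X_j)\to0$ as $j\to\infty$, for every $i$;*
- *(b) the tail of $X$ is trivial;*
- *(c) $X$ is Bernoulli.*

Each of (b) and (c) implies mixing and hence (a). For the converse we first study weak observations of the whole field.

### 6.1. Weak observations are uninformative

Let $\Lambda_r=[-r,r]^d\times\{1,\dots,\ell\}$. Let $v_\kappa(r,t)$ denote (3.1) for the site $(0,\kappa)$ in the marginal $X_{\Lambda_r}$. It increases in $r$; call its limit $\bar v_\kappa(t)$. The next statement is a Gaussian form of Szegedy's sparse tail triviality, which is known to be necessary for the Bernoulli property; see [8].

**Proposition 6.2.** *Under (a), $\bar v_\kappa(t)\to0$ as $t\to0$, for every $\kappa$.*

*Proof.* Suppose not, and let $v^*$ be the smallest positive number among the limits $\bar v_\kappa(0+)$. Put $\varepsilon=v^*/(2^{d+3}\ell)$, and choose $v>0$ with $71v^{1/16}\le\varepsilon$. Let $t(r)$ be the first time at which $\max_\kappa v_\kappa(r,t)=v$.

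Since $v<v^*$, the time $t(r)$ is finite for large $r$ and decreases to zero. By (3.1), $t(r)\ge v/|\Lambda_r|$. Hence there are arbitrarily large $r$ with
$$t(r)\le4^{d+1}t(4r),\tag{6.1}$$
since otherwise $t(4^kr)$ would decay faster than $1/|\Lambda_{4^kr}|$.

Take such an $r$, and let $\kappa$ attain the maximum at time $t(r)$. For large $r$ we must have $\bar v_\kappa(0+)>0$, and so $\bar v_\kappa(0+)\ge v^*$. Consider the marginal on $I=\Lambda_{2r}$, and let $I_1=[-r,r]^d\times\{\kappa\}$. Then $|I_1|\ge n/(2^d\ell)$. By stationarity and monotonicity in the observed set,
$$v_i(t(4r))\le v\quad(i\in I),\qquad v_i(t(r))\ge v\quad(i\in I_1).$$

By (a), for every $\delta>0$ there is $L$ such that all marginals are $(\delta,L)$-sparse. Take $\delta,c,K$ from Theorem 5.1 and set $T=c/L$, which does not depend on $r$. For large $r$ we have $Kt(r)\le T$, and $v_i(T)\ge v_\kappa(r,T)\ge v^*/2$ on $I_1$.

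For large $r$, Proposition 4.3 applies at time $t(4r)$ with ratio $4^{d+1}K$. By (6.1), it gives $\sum_iv_i(Kt(r))\le\varepsilon n$. Theorem 5.1 with $t_1=t(r)$ now yields
$$4\varepsilon n\le\sum_{i\in I_1}v_i(T)\le2\varepsilon n,$$
a contradiction. ∎

### 6.2. Proof of Theorem 6.1

*(a) implies (c).* Fix $\varepsilon>0$. By Propositions 6.2 and 4.1, there is $\delta>0$ such that every finite marginal $X_\Lambda$ has an approximation $Z$ with $\sum_i\mathbb P(X_i\ne Z_i)\le\varepsilon|\Lambda|$, where $Z_i$ depends only on independent variables indexed by $N_\delta(i)$. By (a), there is $R$ such that $N_\delta(i)$ lies within sup-distance $R$ of $i$.

By the Rokhlin lemma [21], there is a factor of i.i.d. collection of disjoint cubes, of any prescribed side length, covering each point with probability at least $1-\varepsilon$. Remove a layer of width $R$ from each cube. If the side length is large, the trimmed cubes still cover each point with probability at least $1-2\varepsilon$. Fill them with independent copies of the corresponding marginal of $X$, and put $1$ elsewhere. The resulting field $\tilde X$ is a factor of i.i.d.

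Take a large box $\Lambda$, with $(X_\Lambda,Z)$ independent of the cubes, and condition on the cubes. The restrictions $Z_Q$ to the trimmed cubes $Q\subseteq\Lambda$ are independent. Independently for each $Q$, draw $\tilde X_Q$ from the conditional law of $X_Q$ given $Z_Q$. These blocks have the joint law required for $\tilde X$, and $(\tilde X_Q,Z_Q)$ has the law of $(X_Q,Z_Q)$.

The expected number of disagreements between $X$ and $\tilde X$ in $\Lambda$ is therefore at most $4\varepsilon|\Lambda|+o(|\Lambda|)$. Thus $\bar d(X,\tilde X)\le4\varepsilon$, and $X$ is Bernoulli.

*(a) implies (b).* By (2.3), applied conditionally, $\mathbb E\operatorname{cov}(X_i,X_j\mid Y_\Lambda(t))$ decreases as $\Lambda$ grows. Its limit $c_t(i,j)\ge0$ is translation invariant. Letting $c\to0$ in Lemma 3.1(2) gives $\mathbb E\langle\mathbf 1,A(t)\mathbf 1\rangle\le n/t$. Hence $\sum_{i,j\in\Lambda}c_t(i,j)\le|\Lambda|/t$ for every box, and so
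$$\sum_jc_t(i,j)\le\ell/t.$$

Let $F$ be finite. Given $Y_\Lambda(t)$, reveal the variables in $F$ one at a time, and bound each increment of the conditional mean of $X_i$ by (2.2) and (2.3). Letting $\Lambda$ grow, we obtain
$$\mathbb E\big|\mathbb E[X_i\mid X_F]-\theta_i\big|\le\max_\kappa\bar v_\kappa(t)^{1/2}+\sum_{j\in F}c_t(i,j).$$
By Proposition 6.2, the left side tends to zero, uniformly in $F$, as the distance from $i$ to $F$ tends to infinity.

Let $g$ be an increasing $[0,1]$-valued function of $X_\Lambda$ for some finite $\Lambda$, and put $f=\mathbb E[g\mid X_F]$. Both $f$ and $\sum_{i\in\Lambda}X_i-g$ are increasing, so
$$\operatorname{var}f=\operatorname{cov}(g,f)\le\sum_{i\in\Lambda}\operatorname{cov}(X_i,f)\le\sum_{i\in\Lambda}\mathbb E\big|\mathbb E[X_i\mid X_F]-\theta_i\big|.$$
The conditional expectation of $g$ given the tail is therefore constant. Such functions span all local functions, so the tail is trivial. ∎

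### 6.3. General state spaces

A real-valued field is $\mathrm{MTP}_2$ if each finite marginal has an $\mathrm{MTP}_2$ density with respect to a product measure.

**Corollary 6.3.** *A stationary square-integrable $\mathrm{MTP}_2$ field on $\mathbb Z^d$ is Bernoulli if and only if $\operatorname{cov}(X_0,X_z)\to0$. If its state space is finite, this is also equivalent to tail triviality.*

*Proof.* For finitely many thresholds $a$, the indicators $\mathbf 1\{X_z>a\}$ form a binary $\mathrm{MTP}_2$ field. This follows by applying the four functions inequality [14, Theorem 2.1] to the cells of the grid defined by the thresholds.

If $\operatorname{cov}(X_0,X_z)\to0$, the covariances of the indicators tend to zero, by (2.1) and $L^2$ approximation with increasing Lipschitz functions. So Theorem 6.1 applies. As the thresholds exhaust the rationals, these Bernoulli factors increase and generate $X$. For a finite state space, finitely many thresholds suffice. The converse follows from mixing. ∎

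In particular, every nonconstant field of this kind with covariances tending to zero has positive entropy and a spectral density.

## 7. Application to ferromagnets

Consider a finite totally ordered state space and a translation invariant, absolutely summable potential on $\mathbb Z^d$. Call the potential *attractive* if each of its energy terms is submodular.

**Theorem 7.1.** *Let $\mu$ be a translation invariant Gibbs measure of an attractive potential.*

1. *If $\mu$ is extremal among Gibbs measures, then it is Bernoulli.*
2. *If the potential has finite range and $\mu$ is K, then it is Bernoulli.*
3. *If $\mu$ is a weak limit of finite-volume distributions with fixed, free or periodic boundary conditions, and its covariances tend to zero, then it is extremal and Bernoulli.*

*Proof.* The finite-volume distributions in (3) are $\mathrm{MTP}_2$, and this property passes to weak limits. A Gibbs measure is extremal exactly when it is tail trivial, so (3) follows from Corollary 6.3.

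An extremal measure is a limit of finite-volume distributions with a fixed typical boundary condition, by reverse martingale convergence. Its covariances tend to zero by tail triviality. This gives (1). For Markov random fields, K implies tail triviality [13], which gives (2). ∎

Theorem 6.1 applies in the same way to every translation invariant weak limit of random-cluster measures with cluster weight $q\ge1$ and deterministic boundary conditions.

We close with three examples showing the role of the hypotheses.

**Example 7.2.** Association cannot replace total positivity. The Riesz product $\prod_{k\ge1}(1+k^{-1/2}\cos4^kx)$ is a singular measure whose Fourier coefficients are nonnegative and tend to zero. The Gaussian sequence with this spectral measure is associated [22] and has zero entropy. Its signs form a nonconstant associated sequence with covariances tending to zero and with zero entropy.

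**Example 7.3.** Ergodicity cannot replace decay of covariances. Let $(\sigma_u)_{u\in\mathbb R}$ be the stationary symmetric two-state Markov chain, and set $X_{(a,b)}=\sigma_{a+b\sqrt2}$. This field on $\mathbb Z^2$ is $\mathrm{MTP}_2$, and every nonzero translation acts ergodically. It is not mixing, since $a+b\sqrt2$ is arbitrarily close to zero at arbitrarily distant sites.

**Example 7.4.** The lattice cannot be replaced by an arbitrary transitive graph. The free Ising measure on a regular tree is $\mathrm{MTP}_2$ and has exponentially decaying covariances. At low temperature it is neither tail trivial [5] nor a factor of i.i.d. [17]; see [20] for the exact factor threshold.

## References

[1] Adams, S. (1992). Følner independence and the amenable Ising model. *Ergodic Theory Dynam. Systems* 12.

[2] Austin, T. On the failure of concentration for the $\ell_\infty$-ball. arXiv:1309.3315.

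[3] Austin, T. (2026). Bernoullicity of unique equilibrium measures and differentiability of the pressure. arXiv:2611.37709.

[4] Bouyrie, R. An unified approach to the Junta theorem for discrete and continuous models. arXiv:1702.00753.

[5] Bleher, P., Ruiz, J. and Zagrebnov, V. (1995). On the purity of the limiting Gibbs state for the Ising model on the Bethe lattice. *J. Stat. Phys.* 79.

[6] Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23.

[7] El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory* 68.

[8] Galicza, P. and Pete, G. Sparse reconstruction in spin systems II: Ising and other factor of IID measures. arXiv:2406.09232.

[9] Gozlan, N., Roberto, C., Samson, P.-M. and Tetali, P. (2021). Transport proofs of some discrete variants of the Prékopa–Leindler inequality. *Ann. Sc. Norm. Super. Pisa* 22.

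[10] Häggström, O., Jonasson, J. and Lyons, R. (2002). Coupling and Bernoullicity in random-cluster and Potts models. *Bernoulli* 8.

[11] Harel, M. and Spinka, Y. Finitary codings for the random-cluster model and other infinite-range monotone models. arXiv:1808.02333.

[12] Hoffman, C. (1999). A Markov random field which is K but not Bernoulli. *Israel J. Math.* 112.

[13] den Hollander, F. and Steif, J. (1997). On K-automorphisms, Bernoulli shifts and Markov random fields. *Ergodic Theory Dynam. Systems* 17.

[14] Karlin, S. and Rinott, Y. (1980). Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.* 10.

[15] Lebowitz, J. (1972). Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems. *Comm. Math. Phys.* 28.

[16] Liu, J. and Yin, Y. (2026). Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

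[17] Lyons, R. (2017). Factors of IID on trees. *Combin. Probab. Comput.* 26.

[18] Nam, D., Sly, A. and Zhang, L. (2022). Ising model on trees and factors of IID. *Comm. Math. Phys.* 389.

[19] Newman, C. (1984). Asymptotic independence and limit theorems for positively and negatively dependent random variables. *IMS Lecture Notes Monogr. Ser.* 5.

[20] OpenAI (2026). The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, github.com/openai/math.

[21] Ornstein, D. and Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. *J. Analyse Math.* 48.

[22] Pitt, L. (1982). Positively correlated normal variables are associated. *Ann. Probab.* 10.

[23] Polyanskiy, Y. and Wu, Y. (2017). Strong data-processing inequalities for channels and Bayesian networks. In *Convexity and Concentration*. Springer.

[24] Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6.

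[25] Verdú, S. (2010). Mismatched estimation and relative entropy. *IEEE Trans. Inform. Theory* 56.
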